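\documentclass[a4paper,abstracton]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\title{List sum-distinguishing edge-colorings of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A coloring of the edges of a graph with numbers is sum-distinguishing if the sums of colors at the two ends of every edge are different. We prove that every finite graph without isolated edges has such a coloring from any lists of size $3$. This confirms the List 1-2-3 Conjecture of Bartnicki, Grytczuk and Niwczyk. The proof rests on a Hall-type condition under which linear forms can simultaneously avoid prescribed values, and we derive two more results from this condition. First, the least size of an essential cover of the $n$-cube by hyperplanes equals $\lceil n/2\rceil+1$. Second, a graph can be oriented so that each vertex $v$ avoids any $\lfloor d(v)/2\rfloor-1$ forbidden outdegrees, which confirms a conjecture of Akbari et al.\ for Eulerian graphs. Both results on graphs extend to infinite graphs.
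\end{abstract}

\section{Introduction}

For a graph $G$ and an edge-coloring $c$ whose colors are numbers, let $\sigma_c(v)$ denote the sum of the colors of the edges incident to a vertex $v$. The coloring $c$ is {\it sum-distinguishing} if $\sigma_c(u)\neq\sigma_c(v)$ for every edge $uv$. An isolated edge rules out such a coloring. Karo\'nski, \L uczak and Thomason~\cite{KLT} asked in 2004 whether the colors $1,2,3$ suffice for all other finite graphs. Their question, known as the 1-2-3 Conjecture, was answered by Keusch.

\begin{thm}{\rm (\cite{Keusch})}
Every finite graph without isolated edges has a sum-distinguishing edge-coloring with colors $1,2,3$.
\end{thm}

In 2009, Bartnicki, Grytczuk and Niwczyk proposed the list version, now called the List 1-2-3 Conjecture.

\begin{conj}\label{list123}{\rm (\cite{BGN})}
Every finite graph without isolated edges has a sum-distinguishing edge-coloring from any lists of three real numbers.
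\end{conj}

Wong and Zhu~\cite{WZ11} conjectured that this remains true if an arbitrary given number is added to the sum at each vertex. This property is called {\it $(1,3)$-choosability}. They later proved that edge lists of size $3$ suffice when every vertex may choose its number from a list of size $2$~\cite{WZ16}. The first constant bound for Conjecture~\ref{list123} was $17$, due to Cao~\cite{Cao}. The best bound known to us is that of Zhu.

\begin{thm}{\rm (\cite{Zhu})}
Every finite graph without isolated edges has a sum-distinguishing edge-coloring from any lists of five real numbers.
\end{thm}

In this paper, we prove Conjecture~\ref{list123}, also in the form of Wong and Zhu. One step of our proof resembles the method by which Kalinowski, Pil\'sniak and Stawiski~\cite{KPS} obtained majority edge-colorings from lists. After the vertices of odd degree are joined in pairs, an Euler tour gives every edge $e$ a successor $e^+$. Each constraint $c(e)\neq c(e^+)$ thereby has an edge of its own, and the list of that edge pays for it. Vertices of infinite degree can be treated by splitting and compactness.

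We also distribute edges among constraints. In~\cite{KPS}, a constraint involves only two edges, so the colors can be chosen greedily along the tour. Our constraints involve many edges, and we use Theorem~\ref{tokens}. It says that such a distribution always yields a solution, provided that every constraint receives one spare unit.

Section~\ref{aux} is devoted to this theorem. Its proof uses classical facts about logarithmic differential forms, in the way introduced for hyperplane arrangements by Esnault, Schechtman and Viehweg~\cite{ESV}. The rest of the paper is elementary. In Section~\ref{three}, we prove Conjecture~\ref{list123}. In Section~\ref{cube}, we solve the problem of Linial and Radhakrishnan~\cite{LR} on essential covers of the cube. Section~\ref{orient} concerns orientations with forbidden outdegrees. There we reach the bound conjectured in~\cite{ADEOS} at vertices of even degree, and miss it by one at vertices of odd degree.

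\vspace{4mm}

Graphs are simple, except that parallel edges are allowed in Section~\ref{orient}. Two edges are {\it adjacent} if they are distinct and have a common end. We write $[n]=\{1,\ldots,n\}$. A polynomial {\it contains} a monomial if the coefficient of that monomial is nonzero, and a variable {\it occurs} in a linear form if its coefficient is nonzero. For vectors $x$ and $h$, we put $x^h=\prod_j x_j^{h_j}$ and $h!=\prod_j h_j!$. All polynomials have complex coefficients.

\section{Auxiliary results}\label{aux}

As in~\cite{BGN,Cao,WZ16,Zhu}, we use Alon's Combinatorial Nullstellensatz.

\begin{thm}\label{CN}{\rm (\cite{Alon})}
Suppose that a polynomial $P\in\C[x_1,\ldots,x_m]$ contains a monomial $x^h$ of degree $\deg P$. If $L_j\subseteq\C$ and $|L_j|>h_j$ for all $j$, then $P$ is nonzero at some point of $L_1\times\cdots\times L_m$.
\end{thm}

To find such a monomial, we need some notation. Let $g_1,\ldots,g_N$ be nonzero polynomials of degree at most $1$ on $\C^n$, and let $M\subseteq\C^n$ be the set on which none of them vanishes. By Hironaka's theorem~\cite{Hir}, we can write $M=X\setminus D$, where $X$ is a smooth projective variety and $D$ is a divisor with simple normal crossings. We work in the analytic topology.

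Near any point of $X$, there are coordinates $z_1,\ldots,z_n$ in which $D=\{z_1\cdots z_s=0\}$. Write $\dlog g=dg/g$. The sheaf $\Omega^1(\log D)$ of {\it logarithmic forms} has the local basis
\[
\dlog z_1,\ldots,\dlog z_s,\ dz_{s+1},\ldots,dz_n,
\]
and $\Omega^p(\log D)$ is its $p$-th exterior power. Every form $\dlog g_i$ is logarithmic. For a component $Z$ of $D$, we denote by $\ord_Z$ the order of vanishing along $Z$.

\begin{thm}\label{logforms}{\rm (\cite{Bri,Del}, see~\cite{ESV})}
For all $p\geq0$ and $q>0$, we have $H^q(X,\Omega^p(\log D))=0$. The space $H^0(X,\Omega^p(\log D))$ is spanned by the forms $\dlog g_{i_1}\wedge\cdots\wedge\dlog g_{i_p}$.
\end{thm}

Let us recall why this holds for every choice of $X$. By Deligne~\cite[3.2.13, 3.2.14]{Del}, global logarithmic forms are closed and inject into $H^*(M,\C)$, and
\[
\dim H^k(M,\C)=\sum_{p+q=k}\dim H^q(X,\Omega^p(\log D)).
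\]
By Brieskorn~\cite[Lemme 5]{Bri}, the listed forms of degree $k$ span $H^k(M,\C)$. Hence they account for the whole sum.

Suppose that $\mu$ assigns an integer $\mu(Z)$ to each component $Z$ of $D$. Let
\[
K_\mu^p=\Omega^p(\log D)\Bigl(-\sum_Z\mu(Z)Z\Bigr).
\]
Locally, the sections of $K^p_\mu$ are the logarithmic forms multiplied by $z^\mu=\prod_{i\leq s}z_i^{\mu(\{z_i=0\})}$. With the exterior derivative, these sheaves form a complex $K_\mu$, whose restriction to $M$ is the holomorphic de Rham complex. The next lemma is standard (cf.~\cite[Section 2]{EV}), and we include its short proof.

\begin{lem}\label{shift}
Let $\mu(Z)\neq0$, and let $\mu'$ arise from $\mu$ by increasing the value at $Z$ by one. Then the inclusion $K_{\mu'}\subseteq K_\mu$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
The quotient $K_\mu/K_{\mu'}$ vanishes outside $Z$. Near a point of $Z$, let $Z=\{z_1=0\}$, and let $\iota$ be the contraction with the vector field $z_1\,\partial/\partial z_1$. It preserves both complexes. If $h$ is holomorphic and $\eta$ is a wedge product of basis forms, then Cartan's formula gives
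\[
(d\iota+\iota d)(hz^\mu\eta)=\Bigl(\mu(Z)h+z_1\frac{\partial h}{\partial z_1}\Bigr)z^\mu\eta.
\]
Thus $d\iota+\iota d$ acts on the quotient as multiplication by $\mu(Z)\neq0$. Therefore, the quotient is exact.
\end{proof}

From now on, the coordinates $y_1,\ldots,y_n$ of $\C^n$ are among the polynomials $g_i$. We put
\[
\omega_0=\dlog y_1\wedge\cdots\wedge\dlog y_n.
\]
In the next two lemmas, $y_0$ stands for the constant $1$.

\begin{lem}\label{pole}
If $\omega_0$ has a pole along a component $Z$ of $D$, then every nonzero polynomial $f=\sum_{i=0}^n\alpha_iy_i$ satisfies $\ord_Z f=\min\{\ord_Z y_i:\alpha_i\neq0\}$.
\end{lem}
\begin{proof}
Near a general point of $Z$, we have $D=\{z=0\}$, and $\omega_0$ generates $\Omega^n(\log D)$. Hence $\dlog y_1,\ldots,\dlog y_n$ is a local basis of $\Omega^1(\log D)$ there.

Choose an index $k$ attaining the minimum, taking $k=0$ if possible. The function $h=f/y_k$ is holomorphic near our point, and we have to show that it does not vanish on $Z$. Suppose that $h=zh'$ with $h'$ holomorphic. Then $dh=z(h'\dlog z+dh')$, so all coefficients of $dh$ in our basis vanish on $Z$. On the other hand,
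\[
dh=\sum_{i\neq k}\alpha_i\frac{y_i}{y_k}(\dlog y_i-\dlog y_k).
\]
The term $\alpha_k$ of $h$ must be cancelled on $Z$, so some index $i\neq k$ also attains the minimum. By the choice of $k$, we have $i\neq0$. The coefficient of $\dlog y_i$ in $dh$ equals $\alpha_iy_i/y_k$, which does not vanish on $Z$. This is a contradiction.
\end{proof}

\begin{lem}\label{coef}
Let $n\geq1$, and let $(f_e)_{e\in E}$ be a finite family of polynomials of degree at most $1$ in $y_1,\ldots,y_n$. Suppose that $E$ is the disjoint union of sets $E_0,\ldots,E_n$ such that the coefficient of $y_i$ in $f_e$ is nonzero whenever $e\in E_i$. Then there exist $Q\subseteq E$ and $R\subseteq[n]$ with $|Q|+|R|=n$ such that $\prod_{e\in E\setminus Q}f_e$ contains the monomial
\[
\prod_{i\in R}y_i^{|E_i|}\prod_{i\in[n]\setminus R}y_i^{|E_i|-1}.
\]
\end{lem}
\begin{proof}
Define $M$, $X$ and $D$ using the polynomials $y_1,\ldots,y_n$ and $f_e$, $e\in E$. The function
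\[
\Phi=\prod_{i=0}^n\ \prod_{e\in E_i}\frac{f_e}{y_i}
\]
has neither zeros nor poles on $M$. For each component $Z$ of $D$, put $\nu(Z)=\ord_Z\Phi$ and $\lambda(Z)=\min\{\nu(Z),1\}$.

First, we show that $\omega_0$ is a global section of $K_\lambda^n$. The sections of this line bundle are the meromorphic $n$-forms that are holomorphic on $M$ and have order at least $\lambda(Z)-1$ along each $Z$. If $\omega_0$ has no pole along $Z$, the condition holds because $\lambda(Z)\leq1$. If it has a pole, then this pole is simple. By Lemma~\ref{pole}, every factor $f_e/y_i$ of $\Phi$ then has order at most $0$ along $Z$. Hence $\lambda(Z)\leq0$, and the condition holds again.

Next, we replace $\omega_0$ by a multiple of $\Phi$. One can pass from $\lambda$ to $\nu$ by repeatedly increasing a positive value by one. By Lemma~\ref{shift}, the inclusion $K_\nu\subseteq K_\lambda$ induces an isomorphism of hypercohomology groups
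\[
\mathbb{H}^n(X,K_\nu)\longrightarrow\mathbb{H}^n(X,K_\lambda).
\]
The sheaf $K_\nu^p=\Phi\cdot\Omega^p(\log D)$ is isomorphic to $\Omega^p(\log D)$, so it has no higher cohomology by Theorem~\ref{logforms}. Thus every class in $\mathbb{H}^n(X,K_\nu)$ is represented by a global section of $K_\nu^n$. Consequently, there is a form $\omega\in H^0(X,\Omega^n(\log D))$ such that $\Phi\omega$ and $\omega_0$ define the same class in $\mathbb{H}^n(X,K_\lambda)$. Restricting to $M$, we see that they have the same de Rham class in $H^n(M,\C)$.

Finally, we integrate over the torus $T=\{y:|y_i|=\varepsilon^i\text{ for } i\in[n]\}$. For small $\varepsilon>0$, the nonzero term of least index in each $f_e$ dominates the other terms on $T$. Hence $T\subseteq M$, and
\[
\int_T\Phi\omega=\int_T\omega_0\neq0.
\]
By Theorem~\ref{logforms}, we may assume that $\omega$ is a single wedge product of $n$ forms $\dlog y_i$, $i\in R$, and $\dlog f_e$, $e\in Q$, and still has $\int_T\Phi\omega\neq0$. Then $\Phi\omega$ is a constant multiple of
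\[
\frac{\prod_{e\in E\setminus Q}f_e}{\prod_{i\in[n]}y_i^{|E_i|}\prod_{i\in R}y_i}\;dy_1\wedge\cdots\wedge dy_n.
\]
By Cauchy's formula, the integral of this form over $T$ is a constant multiple of the coefficient in question. So this coefficient is nonzero.
\end{proof}

We now return to combinatorics. Consider linear forms $\ell_0,\ldots,\ell_n$ in variables $x_1,\ldots,x_m$. A variable may give {\it tokens} to the forms in which it occurs, possibly several to the same form. The following theorem is the basis of all our results.

\begin{thm}\label{tokens}
Let $b_0,\ldots,b_n$ and $k_1,\ldots,k_m$ be non-negative integers. Suppose that tokens can be given so that each variable $x_j$ gives at most $k_j$ of them, the form $\ell_0$ receives at least $b_0$, and every other form $\ell_i$ receives at least $b_i+1$. Then the following hold.
\begin{enumerate}
\item[\rm(a)] The product $\prod_{i=0}^n\ell_i^{b_i}$ contains a monomial in which each $x_j$ has exponent at most $k_j$.
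\item[\rm(b)] If $L_j,F_i\subseteq\C$ satisfy $|L_j|\geq k_j+1$ and $|F_i|\leq b_i$, then there is a point $x\in L_1\times\cdots\times L_m$ with $\ell_i(x)\notin F_i$ for all $i$.
\end{enumerate}
\end{thm}
\begin{proof}
For $n=0$, statement (a) follows from the multinomial theorem. Let $n\geq1$. We may assume that the forms receive exactly the stated numbers of tokens. Write $\ell_i=\sum_j\alpha_{ij}x_j$, and define the transposed forms $f_j=\sum_{i=0}^n\alpha_{ij}y_i$, where $y_0$ is now a variable. Since $\sum_iy_i\ell_i=\sum_jx_jf_j$, taking exponentials gives
\begin{equation}\label{transpose}
\sum_a\frac{y^a\,\ell^a}{a!}=\sum_h\frac{x^h\,f^h}{h!}.
\end{equation}
Hence $\ell^a$ contains $x^h$ if and only if $f^h$ contains $y^a$.

For each token given by $x_j$ to $\ell_i$, we put one copy of $f_j(1,y_1,\ldots,y_n)$ into $E_i$. Then $|E_0|=b_0$ and $|E_i|=b_i+1$ for $i\in[n]$, and Lemma~\ref{coef} provides sets $Q$ and $R$. The product of the polynomials outside $Q$ is $f^h$ evaluated at $y_0=1$, where $h_j\leq k_j$ for all $j$, and
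\[
\sum_jh_j=\sum_{i=0}^n b_i+n-|Q|=\sum_{i=0}^n b_i+|R|.
\]
Put $a_i=b_i+1$ for $i\in R$, and $a_i=b_i$ for all other $i\in\{0,\ldots,n\}$. As $f^h$ is homogeneous of degree $\sum_ia_i$, the lemma says that it contains $y^a$. By~\eqref{transpose}, the polynomial $\ell^a$ contains $x^h$. Since $\ell^b$ divides $\ell^a$, it contains a monomial dividing $x^h$. This proves (a).

For (b), enlarge each $F_i$ to size $b_i$, and apply Theorem~\ref{CN} to $\prod_i\prod_{t\in F_i}(\ell_i-t)$. The homogeneous part of highest degree of this polynomial is $\ell^b$.
\end{proof}

For example, let $A$ be a nonsingular complex matrix of order $n$. Take its rows as forms, and give two tokens along each entry of a nonzero term of $\det A$. By (a), the matrix $(A\,|\,A)$ has an $n\times n$ submatrix with nonzero permanent. This is the complex case of a conjecture of Kahn (see~\cite{Yu}).

\section{Lists of size 3}\label{three}

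Our main result reads as follows.

\begin{thm}\label{main}
A finite graph has a sum-distinguishing edge-coloring from any lists of three real numbers if and only if it has no isolated edge.
\end{thm}

The triangle shows that the size of the lists cannot be decreased. Only the sufficiency needs a proof, and we establish it in a more general form.

\begin{thm}\label{strong}
Let $G$ be a graph of arbitrary order without isolated edges. Let every edge $e$ have a list $L(e)$ of three complex numbers, and let every vertex $v$ have a complex number $w(v)$. Then there is an edge-coloring $c$ from these lists such that
\[
w(u)+\sigma_c(u)\neq w(v)+\sigma_c(v)
\]
for every edge $uv$ whose ends have finite degrees.
\end{thm}

The constraint of an edge $e$ will be paid for by a successor $e^+$. In an Eulerian graph, one could take the next edge of an Euler tour, as in~\cite{KPS}. The following lemma provides successors in almost all graphs.

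\begin{lem}\label{successor}
Let $G$ be a finite connected graph which is not a tree with a perfect matching. Then there is a permutation $e\mapsto e^+$ of $E(G)$ such that $e^+$ is adjacent to $e$ for every $e$.
\end{lem}
\begin{proof}
For $S\subseteq E(G)$, let $N(S)$ be the set of edges adjacent to some edge of $S$. By Hall's theorem, it is enough to prove that $|N(S)|\geq|S|$. Let $I$ be the set of edges of $S$ adjacent to no edge of $S$. Then $I$ is a matching, and $S\setminus I$ and $N(I)$ are disjoint subsets of $N(S)$. So we only need to show that $|N(I)|\geq|I|$.

If $I$ is a perfect matching, then $G$ is not a tree. Hence $|E(G)|\geq|V(G)|=2|I|$, and $|N(I)|=|E(G)|-|I|\geq|I|$. Otherwise, contract every edge of $I$, identify all vertices not covered by $I$, and delete the loops. We obtain a connected multigraph with $|I|+1$ vertices and edge set $N(I)$. Again, $|N(I)|\geq|I|$.
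\end{proof}

\begin{proof}[Proof of Theorem~\ref{strong}]
We may assume that $G$ is connected and has at least two edges. Introduce a variable $x_e$ for the color of each edge $e$. For an edge $e=uv$ whose ends have finite degrees, fix an order of its ends and put
\[
\ell_e=\sum_{f\ni u}x_f-\sum_{f\ni v}x_f,\qquad F_e=\{w(v)-w(u)\}.
\]
The required condition for $e$ is $\ell_e\notin F_e$. Since $G$ is simple, $x_f$ occurs in $\ell_e$ exactly when $f$ is adjacent to $e$. We consider three cases.

\vspace{3mm}

\textbf{Case 1.} The graph $G$ is finite and is not a tree with a perfect matching.

\noindent Take the permutation from Lemma~\ref{successor}. For every edge $e$, let $x_{e^+}$ give two tokens to $\ell_e$. Each variable gives two tokens, and each form receives two. Theorem~\ref{tokens}(b), with all $b_e=1$ and all $k_e=2$, yields the coloring.

\vspace{3mm}

\textbf{Case 2.} The graph $G$ is a finite tree with a perfect matching.

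\noindent Let $u$ be an end of a longest path, and let $v$ be its neighbor. At most one neighbor of $v$ is not a leaf. Because of the perfect matching, at most one neighbor of $v$ is a leaf. Thus $v$ has degree $2$. Put $p=uv$, and let $q$ be the other edge at $v$. Then $\ell_p=\pm x_q$, so the condition for $p$ excludes one value of $x_q$. We delete this value from $L(q)$, leaving at least two values.

The tree $G-u$ has odd order, so Lemma~\ref{successor} gives a permutation of its edges. Let $r$ be the edge with $r^+=q$. The variable $x_q$ gives one token to $\ell_r$. For every other edge $e$ of $G-u$, the variable $x_{e^+}$ gives two tokens to $\ell_e$. Now apply Theorem~\ref{tokens}(b) to the forms $\ell_e$, $e\neq p$, with $\ell_r$ in the role of $\ell_0$. Here all $b_e=1$, while $k_q=1$ and $k_e=2$ for $e\neq q$.

\vspace{3mm}

\textbf{Case 3.} The graph $G$ is infinite.

\noindent Each condition depends on finitely many edges, so it defines a closed subset of the compact space $\prod_eL(e)$. It is therefore enough to satisfy the conditions for a finite set $S$ of edges whose ends have finite degrees. The edges of $S$, together with all edges adjacent to them, form a finite graph without isolated edges. This graph contains every edge of $G$ incident to an end of an edge of $S$. We color its components by Cases 1 and 2, and the remaining edges of $G$ arbitrarily.
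\end{proof}

Using part (a) of Theorem~\ref{tokens} in Cases 1 and 2, we also get the algebraic version of the conjecture, proposed in~\cite{BGN}.

\begin{cor}
If a finite graph has no isolated edges, then $\prod_e\ell_e$ contains a monomial with all exponents at most $2$. In particular, the graph is $(1,3)$-choosable.
\end{cor}

\section{The bound of Linial and Radhakrishnan is exact}\label{cube}

A family of affine hyperplanes in $\mathbb{R}^n$ is an {\it essential cover} of the cube $\{0,1\}^n$ if it covers the cube, no proper subfamily does, and every variable occurs in the equation of some hyperplane. Let $e(n)$ denote the least size of such a family. Linial and Radhakrishnan introduced this notion and proved the following.

\begin{thm}\label{LRthm}{\rm (\cite{LR})}
We have $e(n)=\Omega(\sqrt n)$ and $e(n)\leq\lceil n/2\rceil+1$.
\end{thm}

They conjectured that $e(n)$ grows linearly. After several improvements, the best lower bound known to us is $\Omega(n^{2/3}/(\log n)^{2/3})$, due to Sauermann and Xu~\cite{SX}. For covers in which every variable occurs in every equation, the bound $n/2+1$ was obtained in~\cite{IKV}. Theorem~\ref{tokens} determines $e(n)$ exactly.

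\begin{thm}
For every $n\geq1$, we have $e(n)=\lceil n/2\rceil+1$.
\end{thm}
\begin{proof}
Consider an essential cover with equations $\ell_i(x)=t_i$, $i\in[k]$. For $S\subseteq[k]$, let $N(S)$ be the set of variables occurring in the forms $\ell_i$, $i\in S$, and put $\delta(S)=2|S|-|N(S)|$. By Theorem~\ref{LRthm}, it is enough to prove that $\delta([k])=2k-n\geq2$. Suppose that $\delta([k])\leq1$.

If all values of $\delta$ are at most $1$, let $S=\emptyset$. Otherwise, let $S$ maximize $\delta$. In both cases $S\neq[k]$, and $\delta(S\cup S')\leq\delta(S)+1$ for every $S'\subseteq[k]\setminus S$. This means that
\begin{equation}\label{hall}
|N(S')\setminus N(S)|\geq2|S'|-1.
\end{equation}
Since the cover is essential, some point of the cube lies on no hyperplane indexed by $S$. We fix the variables of $N(S)$ as in this point.

Take two copies of each index in $[k]\setminus S$. By~\eqref{hall} and the defect version of Hall's theorem, all copies but at most one can be matched to distinct unfixed variables occurring in the corresponding forms. Let each matched variable give one token. Every remaining form receives two tokens, except possibly for one form which receives one. By Theorem~\ref{tokens}(b), the unfixed variables can be given values in $\{0,1\}$ so that all remaining equations fail. The resulting point is not covered, a contradiction.
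\end{proof}

\section{Forbidden outdegrees}\label{orient}

Suppose that each vertex $v$ of a graph has a set $F(v)$ of forbidden integers. An orientation is {\it $F$-avoiding} if the outdegree of every vertex $v$ lies outside $F(v)$. Akbari, Dalirrooyfard, Ehsani, Ozeki and Sherkati posed the following conjecture.

\begin{conj}\label{avoid}{\rm (\cite{ADEOS})}
If $G$ is a finite graph and $|F(v)|\leq(d(v)-1)/2$ for every vertex $v$, then $G$ has an $F$-avoiding orientation.
\end{conj}

They proved it with the bound $d(v)/4$. Bradshaw, Chen, Ma, Mohar and Wu~\cite{BCMMW} obtained the bound $\lfloor d(v)/3\rfloor-1$, and also $(\sqrt2-1-o(1))d(v)$ when the maximum degree is subexponential in the minimum degree. Both papers use Theorem~\ref{CN}, applied to essentially the polynomial considered below. We obtain the optimal constant $1/2$, for graphs of any order.

\begin{thm}\label{half}
Let $G$ be a graph of arbitrary order. For every vertex $v$ of finite degree, let $F(v)$ be empty or have at most $\lfloor d(v)/2\rfloor-1$ elements. Then $G$ has an orientation in which every vertex $v$ of finite degree has outdegree outside $F(v)$, and every vertex of infinite degree has outdegree and indegree equal to its degree.
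\end{thm}

The proof starts from an arbitrary orientation and uses the following lemma.

\begin{lem}\label{reorient}
Let $O$ be an orientation of a finite graph $G$, and let $r$ be a vertex with $|F(r)|\leq d^+_O(r)$. Suppose that every other vertex $v$ satisfies $F(v)=\emptyset$ or $|F(v)|\leq d^+_O(v)-1$. Then $G$ has an $F$-avoiding orientation.
\end{lem}
\begin{proof}
Let $x_e\in\{0,1\}$ indicate whether the edge $e$ is reversed. The new outdegree of $v$ equals $d_O^+(v)+\ell_v$, where
\[
\ell_v=\sum_{e\text{ enters }v}x_e-\sum_{e\text{ leaves }v}x_e.
\]
We use the form $\ell_r$ as $\ell_0$, together with the forms $\ell_v$ for the other vertices with $F(v)\neq\emptyset$. Each of these forms receives one token from every edge leaving its vertex in $O$. Apply Theorem~\ref{tokens}(b) with $k_e=1$, $b_v=|F(v)|$, and the sets of forbidden values $F(v)-d_O^+(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{half}]
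First, let $G$ be finite. Join the vertices of odd degree in pairs by new edges, orient each component along an Euler tour, and remove the new edges. Every vertex $v$ now has outdegree at least $\lfloor d(v)/2\rfloor$, so Lemma~\ref{reorient} applies.

Next, let all degrees be finite. By compactness, it suffices to meet the conditions at a finite set $S$ of vertices. For this, we apply the finite case to the graph formed by the edges incident to $S$, forbidding nothing outside $S$.

In general, we split vertices as in~\cite{KPS}. Replace every vertex $v$ of infinite degree by $d(v)$ vertices of degree $6$, partitioning the edges at $v$ among them. Give each new vertex the forbidden set $\{0,6\}$. The new graph has finite degrees and satisfies our assumption, so it has an $F$-avoiding orientation. Each new vertex has both an outgoing and an incoming edge. Hence, back in $G$, the vertex $v$ has $d(v)$ edges of each kind.
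\end{proof}

For even degrees, this bound cannot be improved. Indeed, take $K_{2k+1}$ with $F(v)=\{k,\ldots,2k-1\}$ for all $v$. At most one vertex can have outdegree $2k$. The outdegrees in an $F$-avoiding orientation would therefore sum to at most $2k+2k(k-1)$, which is less than the number of edges.

\begin{cor}
Conjecture~\ref{avoid} holds for connected graphs with at most two vertices of odd degree, and in particular for Eulerian graphs.
\end{cor}
\begin{proof}
If $d(v)$ is even, then $\lfloor(d(v)-1)/2\rfloor=d(v)/2-1$. So Theorem~\ref{half} covers the case without odd degrees. If exactly two vertices $s$ and $r$ have odd degrees, orient the graph along an Euler trail from $s$ to $r$. Their outdegrees are $(d(s)+1)/2$ and $(d(r)-1)/2$, respectively, and Lemma~\ref{reorient} applies.
\end{proof}

We have not proved Conjecture~\ref{avoid} in general: at a vertex of odd degree, Theorem~\ref{half} allows one forbidden value fewer than conjectured. By Theorem~\ref{CN}, the following statement about the forms from Lemma~\ref{reorient} would close this gap.

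\begin{conj}
For every finite graph without isolated vertices, the product $\prod_v\ell_v^{\lfloor(d(v)-1)/2\rfloor}$ contains a monomial with all exponents at most $1$.
\end{conj}

\end{document}
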